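\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\tf}{\mathtt f}
\newcommand{\tZ}{\mathtt Z}
\newcommand{\sn}{\mathsf n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Critical behavior of a diluted disordered polymer model]
{The sharp critical point and the essential singularity\\ of a diluted disordered polymer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

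\begin{document}

\begin{abstract}
We study a polymer attracted to a wall by rare random charges of large intensity $\beta$. We show that the critical density of charges is asymptotic to $\frac34\pi^{1/3}\beta^{-1}e^{-2\beta/3}$, where only the exponential rate was known. For each fixed large $\beta$, we prove that the free energy vanishes like $\exp(-(p-p_c)^{-1/2+o(1)})$, with the exponent predicted by Tang and Chat\'e and by Derrida and Retaux. The proof uses a two-sided renormalization. It covers every positive return exponent, and also the Gaussian pinning model at strong disorder.
\end{abstract}

\maketitle

\section{Introduction}

This work answers two questions on the localization transition of a polymer attracted to a wall by rare and strong charges: where the transition occurs, and how the free energy vanishes there. The model is due to Bodineau and Giacomin \cite{BG}. The exponential decay rate of its critical density was found by Bolthausen, Caravenna and de Tili\`ere \cite{BCT} and, independently, by Toninelli \cite{T}. We replace their logarithmic estimate by an asymptotic equivalence, and we prove that the transition is of infinite order.

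As in \cite{BCT}, the method is renormalization. The difference is that each step is estimated from both sides with matching constants. This lets us follow the true partition function, at criticality, through all scales.

\subsection{The model and the free energy}

Let $S$ be the simple symmetric random walk started at $0$, with law $P$, and let $P_N^+$ be this law conditioned on $S_1,\dots,S_N\ge0$. The charges $(\omega_n)_{n\ge1}$ are i.i.d., with
\begin{equation}\label{eq:env}
\PP(\omega_1=\beta)=p,\qquad \PP(\omega_1=0)=1-p .
\end{equation}
The free energy is
\[
f(\beta,p):=\lim_{N\to\infty}\frac1N\log E_N^+\Big[\exp\Big(\sum_{n=1}^N\omega_n\ind_{\{S_n=0\}}\Big)\Big].
\]
The limit exists almost surely and in $L^1$, and it is deterministic and non-negative \cite{G}. Coupling the charges shows that it is non-decreasing and Lipschitz in $p$. Hence there is a critical density $p_c(\beta)$ such that $f=0$ for $p\le p_c(\beta)$ (delocalization) and $f>0$ for $p>p_c(\beta)$ (localization).

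\subsection{The main result}

Two bounds on $p_c$ were available. Forcing the polymer to visit every charge gives $p_c(\beta)\le Ce^{-2\beta/3}$, see \cite{BG} and \cite[\S1.2]{BCT}. In the other direction, \cite{BCT} and \cite[Theorem 3.4]{T} show that $p_c(\beta)\ge e^{-c\beta}$ for every $c>\frac23$ and $\beta$ large. Our main result is the following.

\begin{thm}\label{th:main}
\textup{(a)} As $\beta\to\infty$,
\[
p_c(\beta)\sim\frac{3\,\pi^{1/3}}{4}\,\frac{e^{-2\beta/3}}{\beta}.
\]
\textup{(b)} There is $\beta_0$ such that, for every fixed $\beta\ge\beta_0$,
\[
f(\beta,p_c(\beta)+\eps)=\exp\big(-\eps^{-1/2+o(1)}\big)\qquad(\eps\downarrow0).
\]
\end{thm}

Part (a) shows that neither of the known strategies is sharp. Visiting every charge loses a factor of order $\beta$. Toninelli's fractional moment method, used with the optimal exponent $\frac23+\frac1\beta$, gives a lower bound of the right order, but one that equals only $2/e$ times the true value.

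Part (b) concerns a long-standing question on disordered pinning models. The general rigorous result is the smoothing inequality of Giacomin and Toninelli \cite{GT} (see also \cite{CdH}), which bounds the free energy by $C\eps^2$. Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} predicted from hierarchical models that at strong disorder it behaves like $\exp(-c\,\eps^{-1/2})$, while Monthus \cite{M} predicted $\exp(-c\,\eps^{-1})$. For the recursive toy model of \cite{DR}, the exponent $\frac12$ was proved, in the same form as (b), by Chen, Dagard, Derrida, Hu, Lifshits and Shi \cite{CDDHLS}. An essential singularity is also known for the copolymer with return exponent zero \cite{BGL}. To our knowledge, no bound beyond the quadratic one was known for a non-hierarchical pinning model with positive return exponent and strong i.i.d.\ disorder.

\subsection{Beyond the simple random walk}

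Let $(\tau,\mathbf P)$ be a renewal process on $\{0,1,2,\dots\}$, started at $0$, such that
\begin{equation}\label{eq:K}
K(n):=\mathbf P(\tau_1=n)\sim C_K\,n^{-(1+\alpha)},\qquad \alpha>0,\quad C_K>0 .
\end{equation}
If $\tau$ is terminating, that is $\bar K:=\sum_nK(n)<1$, then by \cite[Theorem A.4]{G}
\[
U(n):=\mathbf P(n\in\tau)\sim C_U\,n^{-(1+\alpha)},\qquad C_U:=C_K/(1-\bar K)^2 .
\]
With the charges \eqref{eq:env}, set
\begin{equation}\label{eq:tZ}
\tZ_N:=\mathbf E\Big[\exp\Big(\sum_{n=1}^N\omega_n\ind_{\{n\in\tau\}}\Big)\ind_{\{N\in\tau\}}\Big],
\qquad \tf(\beta,p):=\lim_{N\to\infty}\frac1N\log\tZ_N .
\end{equation}
The limit has the properties listed above for $f$. We again call $p_c(\beta)$ its critical density.

\begin{thm}\label{th:renewal}
Assume \eqref{eq:K} and $\bar K<1$. Then
\[
p_c(\beta)\sim\frac{1+\alpha}{2\beta}\,\big(C_U\,e^{\beta}\big)^{-1/(1+\alpha)}\qquad(\beta\to\infty),
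\]
and for every fixed large $\beta$ we have $\tf(\beta,p_c(\beta)+\eps)=\exp(-\eps^{-1/2+o(1)})$ as $\eps\downarrow0$.
\end{thm}

Theorem \ref{th:main} is a special case. Take $K(n)=P(S_1,\dots,S_{2n-1}>0,\,S_{2n}=0)$. Then $f=\tf/2$, because only even sites matter and the boundary condition does not affect the free energy \cite[\S1.3]{BCT}. Moreover $U(n)=\frac1{n+1}\binom{2n}{n}4^{-n}$, so $\alpha=\frac12$ and $C_U=\pi^{-1/2}$.

\subsection{On more general charges}

Our argument applies to any charges that are strong in a suitable sense, see Theorem \ref{th:gen}. The standard Gaussian pinning model is an example. Replace $\omega_n$ in \eqref{eq:tZ} by $\beta\hat\omega_n+h$, with $\hat\omega_n$ i.i.d.\ standard normal. Call $\textsc f(\beta,h)$ the free energy, and set $h_c(\beta):=\sup\{h:\textsc f(\beta,h)=0\}$.

\begin{thm}\label{th:gauss}
Assume \eqref{eq:K}, with $\tau$ terminating or not. As $\beta\to\infty$,
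\[
h_c(\beta)=-\frac{\beta^2}{2(1+\alpha)}-2(1+\alpha)\log\frac{\beta}{1+\alpha}-\log C_K+o(1),
\]
and for every fixed large $\beta$ we have $\textsc f(\beta,h_c(\beta)+\eps)=\exp(-\eps^{-1/2+o(1)})$ as $\eps\downarrow0$.
\end{thm}

The leading term is due to Toninelli \cite[(3.8)]{T}. For $\alpha<\frac12$ the restriction to large $\beta$ cannot be removed, since weak disorder leaves the critical exponent $1/\alpha$ unchanged \cite{A}.

We do not obtain the prediction of \cite{DR} in its strongest form, which asserts that $\sqrt\eps\,\log\textsc f(\beta,h_c+\eps)$ converges. Nor do we treat small $\beta$ for $\alpha\ge\frac12$, or non-constant slowly varying corrections in \eqref{eq:K}.

\section{Strategy of the proof: a renormalization procedure}

We first reduce the above theorems to a single statement. We then fix the notation and outline its proof.

\subsection{A preliminary transformation}

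Set $s:=1+\alpha$ and $\gamma:=1/s$. Let $u:\N\to[0,\infty)$ satisfy $n^su(n)\to1$, and let $(w_n)_{n\ge1}$ be i.i.d.\ and non-negative. A \emph{path} is a finite non-empty set $A=\{a_1<\dots<a_l\}\subset\N$. Its weight is
\[
w(A):=\prod_{i=1}^lw_{a_i}\prod_{i=1}^{l-1}u(a_{i+1}-a_i).
\]
Define
\[
Z_n(h):=u(n)+\sum_{A\subset[1,n-1]}e^{h|A|}\,u(\min A)\,w(A)\,u(n-\max A)
\]
and $F(h):=\limsup_{n}\frac1n\log Z_n(h)$. The function $F$ is non-negative and non-decreasing. Statements about it hold almost surely.

\begin{thm}\label{th:gen}
Given $u$, $M_0<\infty$ and $\eta>0$, there is $b_0$ with the following property. Suppose that, for some $b\ge b_0$,
\begin{equation}\label{eq:hyp}
\E\Big[w_1^\gamma\Big(1+\frac{\gamma\log^+w_1}{b}\Big)^4\Big]\le\frac{M_0}b,
\qquad \fm:=\gamma\,\E\big[w_1^\gamma\log^+w_1\big]\in[\tfrac14,1].
\end{equation}
Then there is $h_*$, with $|h_*+s\log(2\fm)|\le\eta$, such that $F(h)=0$ for $h\le h_*$ and
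\[
F(h_*+\eps)=\exp\big(-\eps^{-1/2+o(1)}\big)\qquad(\eps\downarrow0).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{th:renewal}]
Put $z:=e^\beta-1$ and write $\tf[z,p]$ for $\tf(\beta,p)$. Expand the product $\prod_{n<N}(1+(e^{\omega_n}-1)\ind_{\{n\in\tau\}})$ in \eqref{eq:tZ}. This gives $\tZ_N=C_Ue^{\omega_N}Z_N(0)$, with $u=U/C_U$ and $w_n=C_U(e^{\omega_n}-1)$. Hence $F(h)=\tf[e^hz,p]$.

Let $b:=\gamma\log(C_Uz)$ and $p=\fm e^{-b}/b$, with $\fm\in[\frac14,1]$. Then \eqref{eq:hyp} holds with $M_0=16$. So, for $\beta$ large, $h_*>0$ if $\fm<\frac12$ is fixed, and $h_*<0$ if $\fm>\frac12$ is fixed. Thus $p_c\sim e^{-b}/(2b)$, which is the first claim.

For the second claim, we show that for small $\eps>0$
\begin{equation}\label{eq:comp}
\tf[(1+\eps)z,p]\le\tf[z,(1+\eps)p]\le\tf[(1+e^\beta\eps)z,p].
\end{equation}
Given the other charges, placing a charge at one site multiplies $\tZ_N$ by $1+zt$, where $t\in[0,1]$ does not depend on that charge. For $v=zt\in[0,z]$ and $\eps\le1$,
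\[
\log(1+(1+\eps)v)\le(1+\eps)\log(1+v)\le\log(1+(1+e^\beta\eps)v).
\]
Changing the law of one site at a time in $\E\log\tZ_N$ gives \eqref{eq:comp}.

Now take $p=p_c$. Since $\tf[z,p_c]=0$, we have $h_*\ge0$. The second inequality in \eqref{eq:comp} excludes $h_*>0$. So $h_*=0$, and \eqref{eq:comp} transfers the behavior of $F$ to $\tf(\beta,\cdot)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gauss}]
Take $u=K/C_K$ and $w_n=C_Ke^{\beta\hat\omega_n+h_0}$, so that $F(h)=\textsc f(\beta,h_0+h)$. Let $b:=\gamma^2\beta^2/2$ and $h_0:=-s(b+\log(2b))-\log C_K$. Then $\E w_1^\gamma=1/(2b)$. Under the law tilted by $w_1^\gamma$, the variable $\gamma\log w_1$ is normal with mean $b-\log(2b)$ and variance $2b$. Hence \eqref{eq:hyp} holds with $M_0=9$ for $\beta$ large, and $\fm\to\frac12$. Therefore $h_c=h_0+h_*=h_0+o(1)$, and both claims follow.
\end{proof}

\subsection{Some basic notations}

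Starting from $\xi_0:=b$ and $N_0:=1$, define
\[
L_k:=\big\lceil e^{\xi_k/\log\xi_k}\big\rceil,\qquad \Delta_k:=\log L_k,\qquad
\xi_{k+1}:=\xi_k+\Delta_k,\qquad N_{k+1}:=L_kN_k .
\]
Thus $N_k=e^{\xi_k-b}$. We usually omit the level $k$, and mark quantities at level $k+1$ with a prime. At each level we also set
\[
\delta:=\Delta/\xi,\qquad\rho:=\xi^{-1/2},\qquad\theta:=\Delta-\sqrt\Delta,\qquad
\zeta:=\delta^{(1+\gamma)/2},\qquad\br x:=1+x^+/\xi .
\]
As $\xi\to\infty$ we have $\delta\sim1/\log\xi$, $\Delta'=(1+O(\delta))\Delta$, $\zeta^s=o(\delta)$ and $\delta=o(\zeta)$. Moreover $\sum_{i<k}\delta_i\sim\log\xi_k$ as $k\to\infty$, and $\br{x+y}\le\br x\br y$.

A \emph{block} of level $k$ is a set $I=\{jN+1,\dots,(j+1)N\}$. For a path $A\subset I$, put
\begin{gather*}
\partial^-(A):=\min A-\min I+1,\qquad\partial^+(A):=\max I-\max A+1,\\
\chi^\pm(A):=\max\{1,\rho N/\partial^\pm(A)\}^{s/2},\qquad
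\widehat w(A):=N^{-s}\chi^-(A)\chi^+(A)\,w(A).
\end{gather*}
The factors $\chi^\pm$ will pay for short jumps between adjacent blocks. The path is \emph{inner} if both $\partial^\pm(A)\ge\rho N$, in which case $\chi^\pm(A)=1$. The \emph{norm} of a family of paths in $I$ is $(\sum_A\widehat w(A))^\gamma$. Norms of disjoint families combine through the $\ell^s$ norm $\|\cdot\|_s$.

To each block we attach the following random variables:
\begin{itemize}
\item $V$ is the norm of all its paths, and $X:=\log V$;
\item $V^\partial$ is the norm of its non-inner paths;
\item $\sn\in[1,N]$ is the mean of $|A|$ over its inner paths, weighted by $w(A)$ (or $1$ if these weights all vanish).
\end{itemize}
The block is \emph{clean} if $V^\partial\le\zeta V$. At level $0$ we have $V=w_1^\gamma$, and every block is clean.

The state of the system at level $k$ is the finite measure $g$ on $\R$ given by
\[
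g(\varphi):=\E[V\varphi(X)].
\]
We write $g^c$ for the same measure restricted to clean blocks, and we set
\[
m_0:=g(\R),\qquad m_j:=g\big((x^+)^j\big),\qquad \ell:=g([\theta,\infty)),\qquad D:=2m_1-1 .
\]
Our standing bound, for a constant $M\ge1$, is
\begin{equation}\tag{H}
g(\br x^4)\le M/\xi .
\end{equation}

\emph{Convention.} The constants $c,C$ and the symbols $O(\cdot),o(\cdot)$ may depend on $u$ and $M$, but not on $k$, $b$ or the law of $w_1$. They refer to the limit $\xi\to\infty$. Since $\xi\ge b$, we can and do assume that $\xi$ is large.

\subsection{The renormalization procedure}

A block of level $k+1$ consists of $L$ blocks of level $k$. We compare $g'$ with $g$, and then iterate.

\smallskip\noindent
\emph{Renormalizing the partition function (Section \ref{sec:pf}).}
A sub-block visited alone contributes the norm $V/L$, so $X$ decreases by $\Delta$. Two sub-blocks at distance $d$ contribute about $V_iV_j/(Ld)$, and $\sum_{d<L}1/d\sim\Delta$. Thus $g$ approximately solves
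\begin{equation}\label{eq:DR}
\partial_\xi g=\partial_xg+g*g\qquad(x>0),
\end{equation}
with absorption at $0$. This is the continuum equation of Derrida and Retaux \cite[(30)]{DR}. It serves only as a guide: the proof uses discrete inequalities. Merging nearby charges and erasing weak isolated ones is the idea of \cite{BCT}. Fractional powers of the partition function were used in \cite{T}, and on blocks in \cite{DGLT}.

\smallskip\noindent
\emph{Renormalizing the environment (Section \ref{sec:env}).}
Equation \eqref{eq:DR} gives $\partial_\xi D=2m_0D$, so that criticality means $m_1=\frac12$. This is the analogue of the criterion of Collet, Eckmann, Glaser and Martin \cite{CEGM}. We find a value $h_*$ for which $m_1$ stays close to $\frac12$ at all levels, and we show that $m_0$ then behaves like $1/\xi$ on average.

\smallskip\noindent
\emph{Completing the proof (Section \ref{sec:proof}).}
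At $h_*$, the relevant blocks carry $\xi^{2+o(1)}$ contacts. A perturbation $\eps$ is therefore felt when $\xi\approx\eps^{-1/2}$, that is on the length scale $\exp(\eps^{-1/2+o(1)})$. Counting contacts in the critical system parallels the count of open paths in \cite{CDDHLS}.

\section{Renormalization of the partition function}\label{sec:pf}

In this section (H) holds at level $k$. We fix a block of level $k+1$ and number its sub-blocks $1,\dots,L$. They are independent and identically distributed, and $V_j,X_j,\sn_j$ refer to the $j$-th one.

The \emph{type} of a path is the set $J$ of sub-blocks that it meets. We write $V_J:=\prod_{j\in J}V_j$. An index $j$ is \emph{central} if $\rho L+1\le j\le L-\rho L$, and a type is central if all its elements are. Paths of central type are inner at level $k+1$. We call $\cR$ the set of \emph{residual} types: those that are not central or have $|J|\ge3$.

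\begin{lem}\label{lem:c}
There are deterministic numbers $c_J\le\xi^{|J|-1}$ such that every path $A$ of type $J$, with pieces $A_j$ in the sub-blocks, satisfies
\begin{equation}\label{eq:cJ}
\widehat w'(A)\le c_J^s\prod_{j\in J}\widehat w(A_j).
\end{equation}
In particular the paths of type $J$ have norm at most $c_JV_J$. For central $i<j$ we have $c_{\{j\}}=1/L$ and $c_{\{i,j\}}=\kappa_{j-i}/L$, where
\begin{equation}\label{eq:kappa}
\kappa_d\le\frac C{\rho d},\qquad\sum_{d<L}\kappa_d=(1+o(1))\Delta .
\end{equation}
Finally, for every fixed $\Gamma>0$,
\begin{equation}\label{eq:res}
\sum_{J\in\cR}c_J\,(\Gamma/\xi)^{|J|-1}=O(\delta^2).
\end{equation}
\end{lem}

\begin{proof}
Let $A$ and $\tilde A$ be paths in two blocks of level $k$, the second one $d$ places to the right of the first. The jump $l=\min\tilde A-\max A$ satisfies
\begin{equation}\label{eq:jump}
N^su(l)\le\kappa_d^s\,\chi^+(A)\chi^-(\tilde A),
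\end{equation}
where $\kappa_1:=C/\rho$ and $\kappa_d:=(d-1)^{-1}\sup_{n\ge d-1}nu(n)^\gamma$ for $d\ge2$. Indeed $l\ge(\partial^+(A)\partial^-(\tilde A))^{1/2}$ if $d=1$, and $l\ge(d-1)N$ if $d\ge2$. Since $d\kappa_d\to1$ and $1/\rho=o(\Delta)$, we get \eqref{eq:kappa}.

Put $e_1:=L^{1/2}$ and $e_j:=\max\{1,\rho L/(j-1)\}^{1/2}$ for $j\ge2$. A path starting in sub-block $j$ has $\chi'^-(A)\le e_j^s\chi^-(A_j)$, and symmetrically at the other end. Hence \eqref{eq:cJ} holds for $J=\{j_1<\dots<j_n\}$ with
\[
c_J:=L^{-1}\,e_{j_1}\,e_{L+1-j_n}\prod_{i<n}\kappa_{j_{i+1}-j_i}.
\]
As $e_j\le L^{1/2}$, we have $c_J\le(C/\rho)^{n-1}\le\xi^{n-1}$. The values for central types are as stated.

It remains to prove \eqref{eq:res}. Since $\sum_{j<\rho L+1}e_j\le C\rho L$, the non-central singletons have total coefficient $O(\rho)$. Next, $e_j\le C(L/j)^{1/2}$, so $\sum_{i+i'=t}e_ie_{i'}\le CL$ for every $t$. Summing over $j_1$ with the gaps fixed gives $\sum_{|J|=n}c_J\le C(2\Delta)^{n-1}$. In the same way, the pairs at distance greater than $L/2$ have total coefficient $O(1)$. For a pair at distance at most $L/2$, at most one of the two factors $e$ exceeds $1$, so the non-central ones contribute $O(\rho\Delta)$. The sum in \eqref{eq:res} is therefore at most $C\rho+C(\rho\Delta+1)/\xi+C\sum_{n\ge3}(2\Gamma\delta)^{n-1}=O(\delta^2)$.
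\end{proof}

We call a positive Lipschitz-continuous function on bounded sets $\varphi$ \emph{admissible} if $0\le(\log\varphi)'\le\xi^{-1/2}$ almost everywhere and $\varphi(x)\le C\br x^4$. Set $\psi(v):=v\varphi(\log v)$, with $\psi(0):=0$. Then $\psi$ is increasing, and $\psi(v)/v^t$ is non-increasing for $t:=1+\xi^{-1/2}\le s$. It follows that $\psi(\|(v_i)\|_t)\le\sum_i\psi(v_i)$. Comparing norms, we obtain
\begin{equation}\label{eq:sub}
\psi\big(\|(v_i)\|_s\big)\le\sum_i\psi(v_i),\qquad
\psi(v_1+\dots+v_n)\le n^{1/\sqrt\xi}\sum_i\psi(v_i).
\end{equation}

\begin{prop}\label{prop:up}
For admissible $\varphi$,
\begin{equation}\label{eq:up}
g'(\varphi)\le\int_{x\ge\theta}\varphi(x-\Delta)\,g(\dd x)
+\Delta\iint\varphi(x+y)\,g(\dd x)g(\dd y)+o(\delta/\xi).
\end{equation}
Moreover
\begin{equation}\label{eq:clean}
\E\big[V'\br{X'}^4;\ \text{the block is not clean}\big]=o(\delta/\xi).
\end{equation}
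\end{prop}

\begin{proof}
We have $V'\le\|(c_JV_J)_J\|_s$. We group the central singletons with $X_j<\theta$ into one term $T$, with $T^s:=L^{-s}\sum_jV_j^s\ind_{\{X_j<\theta\}}$, and apply \eqref{eq:sub}. There are four contributions.

First, $\E T^s\le L^{1-s}e^{\alpha\theta}m_0=e^{-\alpha\sqrt\Delta}m_0$. Since $\psi(T)\le\varphi(0)(T+T^s)$, Jensen's inequality gives
\begin{equation}\label{eq:dead}
\E\psi(T)\le Ce^{-\alpha\gamma\sqrt\Delta}(m_0^\gamma+m_0)=o(\delta/\xi).
\end{equation}
Second, the remaining central singletons give at most the first integral in \eqref{eq:up}.

Third, for a central pair we have $\log c_J\le\log\xi$, and $\varphi(x+\log\xi)\le(1+o(1))\varphi(x)$. By \eqref{eq:kappa}, these pairs give at most $(1+o(1))$ times the second term in \eqref{eq:up}. That term is $O(\delta/\xi)$ by (H).

Fourth, $\br{\log(c_JV_J)}\le2^{|J|}\prod_{j\in J}\br{X_j}$. So (H) and \eqref{eq:res} yield
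\begin{equation}\label{eq:resid}
\sum_{J\in\cR}\E\psi(c_JV_J)\le C\sum_{J\in\cR}c_J(16M/\xi)^{|J|}=O(\delta^2/\xi).
\end{equation}
This proves \eqref{eq:up}.

Only non-central types contribute to $V'^\partial$. Taking $\varphi=\br x^4$ in \eqref{eq:resid}, we get $\E\psi(V'^\partial)=O(\delta^2/\xi)$. If the block is not clean, then $V'<V'^\partial/\zeta'$, so $\psi(V')\le C\zeta^{-1}\psi(V'^\partial)$. As $\delta=o(\zeta)$, \eqref{eq:clean} follows.
\end{proof}

For the matching lower bound, we identify events on which one type carries almost all the weight. Let $\cP$ be the set of central pairs $\{i<j\}$ with $\Delta\le j-i\le Le^{-2\sqrt\Delta}$.

\begin{prop}\label{prop:low}
There are events $G_j$, for $j$ central, and $G_{ij}$, for $\{i,j\}\in\cP$, each independent of the sub-blocks indexing it, such that
\begin{equation}\label{eq:G}
\frac1L\sum_j\PP(G_j)=1-o(\delta),\qquad
\sum_{\{i,j\}\in\cP}\frac{\PP(G_{ij})}{L(j-i)}=(1-o(1))\Delta ,
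\end{equation}
and with the following property. The events
\[
E_j:=G_j\cap\{j\text{ is clean},\ X_j\ge\Delta\},\qquad
E_{ij}:=G_{ij}\cap\{i,j\text{ are clean},\ X_i,X_j\ge\theta\}
\]
are pairwise disjoint. On each of them the block of level $k+1$ is clean, and
\begin{align*}
\text{on }E_j:&\quad V'=(1+o(\delta))\,\frac{V_j}L,&&\sn'\ge(1-o(\delta))\,\sn_j;\\
\text{on }E_{ij}:&\quad V'=(1+o(1))\,\frac{V_iV_j}{L(j-i)},&&\sn'\ge(1-o(1))(\sn_i+\sn_j).
\end{align*}
In particular $X'\in[X_j-\Delta-1,X_j]$ on $E_j$, and $X'\in[X_i+X_j-2\Delta,X_i+X_j]$ on $E_{ij}$.
\end{prop}

\begin{proof}
For a set $H$ of indices, let $Y_H:=\|(c_JV_J)_{J\cap H=\emptyset}\|_s$. By Lemma \ref{lem:c},
\begin{equation}\label{eq:Y}
\PP(Y_H>\zeta/16)\le\frac{16}\zeta\sum_Jc_Jm_0^{|J|}=O\big(1/(\zeta\xi)\big)=o(\delta).
\end{equation}

\emph{One sub-block.} Let $B_j$ be the $\ell^s$ norm of the numbers $Lc_JV_{J\setminus\{j\}}$, over the types $J\ni j$ with $|J|\ge2$. We claim that
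\begin{equation}\label{eq:B}
\frac1L\sum_{j\text{ central}}\PP(B_j>\zeta/8)=o(\delta).
\end{equation}
The part of $B_j$ coming from residual types has mean, averaged over $j$, at most $\sum_{J\in\cR}|J|\,c_Jm_0^{|J|-1}=O(\delta^2)$. By Markov's inequality it exceeds $\zeta/16$ with average probability $O(\delta^2/\zeta)=o(\delta)$. The part coming from central pairs exceeds $\zeta/16$ with probability at most
\[
2\sum_{d\ge1}\E\min\{1,(16\kappa_dV/\zeta)^s\}\le\frac{Cm_0}{\rho\zeta}=o(\delta).
\]
Here we used \eqref{eq:kappa} and the bound $\sum_d\min\{1,(t/d)^s\}\le Ct$, valid because $s>1$. This proves \eqref{eq:B}.

Define $G_j:=\{Y_{\{j\}}\le\zeta/16,\ B_j\le\zeta/8\}$. Since $\rho=o(\delta)$, the first relation in \eqref{eq:G} follows. On $E_j$ we have $V_j/L\ge1$. So the paths of type other than $\{j\}$ have norm at most
\[
Y_{\{j\}}+B_jV_j/L\le\tfrac14\zeta\,V_j/L .
\]
The paths of type $\{j\}$ are inner and have norm at most $V_j/L$. Among them, those that are inner in sub-block $j$ have norm at least $(1-\zeta^s)^\gamma V_j/L$, and their mean cardinality is $\sn_j$. Since $\zeta^s=o(\delta)$, the claims on $V'$ and $\sn'$ follow. Also $V'^\partial\le\frac12\zeta V'\le\zeta'V'$, so the block is clean.

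\emph{Two sub-blocks.} Let $\{i,j\}\in\cP$ and $d:=j-i$. Define $B_j^i\le B_j$ like $B_j$, using only the types that avoid $i$, and define $B_i^j$ symmetrically. Let $B_{ij}$ be the $\ell^s$ norm of the numbers $Ld\,c_JV_{J\setminus\{i,j\}}$, over $J\supsetneq\{i,j\}$. Set
\[
G_{ij}:=\{Y_{\{i,j\}}\le\zeta/16,\ B_{ij}\le\zeta/16,\ B_i^j\le1,\ B_j^i\le1\}.
\]
We have $\sum_\cP1/(Ld)=(1-o(1))\Delta$, and by Markov's inequality and \eqref{eq:res},
\[
\sum_\cP\frac{\PP(B_{ij}>\zeta/16)}{Ld}\le\frac{16}\zeta\sum_{|J|\ge3}|J|^2c_Jm_0^{|J|-2}=O(\xi\delta^2/\zeta)=o(\Delta).
\]
Together with \eqref{eq:Y} and \eqref{eq:B}, this gives the second relation in \eqref{eq:G}.

Put $\Pi:=V_iV_j/(Ld)$. On $E_{ij}$, the bounds $X_i,X_j\ge\theta$ and $d\le Le^{-2\sqrt\Delta}$ give $\Pi\ge1$ and $\max\{V_i,V_j\}/L\le e^{-\sqrt\Delta}\Pi$. So the paths of type other than $\{i,j\}$ have norm at most
\[
Y_{\{i,j\}}+B_{ij}\Pi+(1+B_i^j)V_i/L+(1+B_j^i)V_j/L\le\tfrac14\zeta\,\Pi .
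\]
Since $d\ge\Delta$, a path $A_i\cup A_j$ of type $\{i,j\}$ has weight $(1+o(1))(dN)^{-s}w(A_i)w(A_j)$, uniformly. Both sub-blocks are clean, so these paths have norm $(1+o(1))\Pi$, and the same is true of those with both pieces inner. The claims follow as before.

On each event a different type carries more than half of $V'^s$. Hence the events are disjoint.
\end{proof}

\section{Renormalization of the environment}\label{sec:env}

We now follow the measure $g$ through the levels, by means of its first moments.

\begin{lem}\label{lem:mom}
If \textup{(H)} holds at all levels up to $k$, then
\begin{gather}
m_0'\le\ell+\Delta m_0^2+o(\delta/\xi),\label{eq:m0}\\
\Delta(2\ell m_1-m_0)-o(\delta)\le m_1'-m_1\le\Delta(2m_0m_1-\ell)+o(\delta),\label{eq:m1}\\
\Delta(2\ell m_3+3Dm_2)-o(\delta\xi^2)\le m_3'-m_3\le\Delta(2m_0m_3+3Dm_2)+o(\delta\xi^2),\label{eq:m3}\\
m_4'-m_4\le\Delta(2m_0m_4+4Dm_3+6m_2^2)+o(\delta\xi^3).\label{eq:m4}
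\end{gather}
\end{lem}

\begin{proof}
Relation \eqref{eq:m0} is \eqref{eq:up} with $\varphi=1$. For $1\le j\le4$, put $\tilde m_j:=g(((x-\Delta)^+)^j)$. The function $(\delta^2+x^+/\xi)^j$ is admissible, and it exceeds $(x^+/\xi)^j$ by $O(\delta^2)\br x^4$. So \eqref{eq:up} gives
\[
m_j'\le\tilde m_j+\Delta\sum_{i=0}^j\binom ji m_im_{j-i}+o(\delta\xi^{j-1}).
\]
On the other hand, Proposition \ref{prop:low} gives
\begin{align*}
m_j'\ge{}&(1-o(\delta))\int((x-\Delta-1)^+)^j\,g^c(\dd x)\\
&+(1-o(1))\Delta\iint_{x,y\ge\theta}((x+y-2\Delta)^+)^j\,g^c(\dd x)g^c(\dd y).
\end{align*}
By \eqref{eq:clean} at the previous level, we may replace $g^c$ by $g$ at a cost $o(\delta\xi^{j-1})$. By (H), dropping the shifts $1$ and $2\Delta$ has the same cost. Restricting $g$ to $[\theta,\infty)$ turns $m_0$ into $\ell$, and changes $m_i$ by $O(\delta\xi^{i-1})$ for $i\ge1$. So the reverse inequality holds, with $m_0$ replaced by $\ell$ in the sum.

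Finally, $m_1-\Delta m_0\le\tilde m_1\le m_1-\theta\ell=m_1-\Delta\ell+o(\delta)$. For $j\ge2$, Taylor's formula gives $\tilde m_j=m_j-j\Delta m_{j-1}+O(\delta^2\xi^{j-1})$. Collecting terms proves the lemma.
\end{proof}

The next lemma shows that (H) propagates as long as $m_1$ is close to $\frac12$. We fix $\eta_0:=10^{-3}$ and write $r:=\Delta m_0$.

\begin{lem}\label{lem:stab}
Given $M_0$, there is $M$ such that the following holds for $b$ large. Suppose that \textup{(H)} holds at level $0$ with constant $3M_0$, and that $|D|\le\eta_0$ at all levels up to $k$. Then at all these levels \textup{(H)} holds with constant $M$, and
\[
m_0\ge c/\xi,\qquad c\,\xi^2\le m_3\le C\xi^2 .
\]
\end{lem}

\begin{proof}
Set $\lambda:=\sqrt{m_3}$ and
\[
\cL:=\frac{m_0\,m_4^3}{m_3^4}=(m_0\lambda)\Big(\frac{m_4}{\lambda^3}\Big)^3 .
\]
As $0.49\le m_1\le0.51$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
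\begin{gathered}
m_0\lambda\ge m_1^{3/2}\ge\tfrac14,\qquad m_4\ge\lambda^3,\qquad m_2\le\lambda,\\
m_1m_2\le m_0m_3,\qquad m_1m_3\le m_0m_4,\qquad m_2^2\le\cL^{-1/3}m_0m_4 .
\end{gathered}
\end{equation}
The last of these is equivalent to $m_2^3\le m_0m_3^2$. We prove by induction that
\begin{equation}\label{eq:ind}
\cL\le\cL_*,\qquad c_*\xi\le\lambda\le C_*\xi .
\end{equation}
The constants satisfy $\cL_*\ge2\cdot36^3$, $c_*\le\frac17$ and $C_*\ge\cL_*+1$, and are chosen so that \eqref{eq:ind} holds at level $0$. They depend only on $M_0$, because at that level $m_j\le3M_0b^{j-1}$ and $\lambda\ge1/(4m_0)$.

By \eqref{eq:holder}, the bounds \eqref{eq:ind} imply $\frac14\le m_0\lambda\le\cL_*$ and $m_4\le(4\cL_*)^{1/3}\lambda^3$. This gives (H) with a constant $M$ that depends only on $M_0$, as well as the other claims. In particular $c\delta\le r\le C\delta$.

Assume \eqref{eq:ind} up to some level, and put $\sigma:=1-\ell/m_0\in[0,1]$. Lemma \ref{lem:mom} and \eqref{eq:holder} yield
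\begin{align*}
\log(m_0'/m_0)&\le-\sigma+r+o(\delta),\\
\log(m_4'/m_4)&\le r\,(2+9\eta_0+6\cL^{-1/3})+o(\delta),\\
\log(m_3'/m_3)&\ge r\,(2-2\sigma-7\eta_0)-o(\delta).
\end{align*}
Since $8r\sigma\le\sigma$, we obtain
\[
\log(\cL'/\cL)\le r\,\big(-1+55\eta_0+18\cL^{-1/3}+o(1)\big).
\]
Thus $\cL'\le\cL$ if $\cL\ge36^3$. Otherwise $\cL'\le2\cL$, because $\cL\ge\frac14$ and $r=o(1)$. In both cases $\cL'\le\cL_*$.

H\"older's inequality on $[\theta,\infty)$ gives $\ell\lambda\ge(m_1-r)^{3/2}\ge\frac14$. So \eqref{eq:m3} implies
\[
\tfrac13\Delta\lambda\le m_3'-m_3\le(2\cL_*+1)\Delta\lambda .
\]
Hence $\Delta/7\le\lambda'-\lambda\le(\cL_*+1)\Delta$. As $\xi'-\xi=\Delta$, the bounds on $\lambda$ persist.
\end{proof}

We can now select the critical value of $h$.

\begin{prop}\label{prop:crit}
Assume \eqref{eq:hyp} with $b$ large. There is $h_*\in[-s,s]$ such that, for the weights $e^{h_*}w_n$, the conclusions of Lemma \ref{lem:stab} hold at every level and
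\begin{equation}\label{eq:crit}
2m_1=1+o(1).
\end{equation}
Moreover, as $k\to\infty$,
\begin{equation}\label{eq:S}
\sum_{i<k}(\Delta m_0)_i\sim\sum_{i<k}(\Delta\ell)_i\sim\log\xi_k ,
\end{equation}
where the subscript $i$ indicates the level.
\end{prop}

\begin{proof}
For $|h|\le s$, the weights $e^hw_n$ satisfy (H) at level $0$ with constant $3M_0$. At that level
\begin{equation}\label{eq:init}
m_1=e^{\gamma h}(\fm+O(1/b)).
\end{equation}
Call a level \emph{regular} if $|D|\le\eta_0$ there and at all earlier levels. Lemmas \ref{lem:mom} and \ref{lem:stab} apply at regular levels.

\emph{Instability.} At a regular level, multiplying \eqref{eq:m0} by $\Delta$ and using $\Delta'=(1+O(\delta))\Delta$ gives
\begin{equation}\label{eq:strip}
\Delta(m_0-\ell)\le r-r'+O(\delta^2).
\end{equation}
By \eqref{eq:m1}, we have $|D'-D|=O(\delta)$ and $|D'-D-2rD|\le4\Delta(m_0-\ell)+o(\delta)$. Hence both quantities $D^\pm:=\pm D-4r$ satisfy
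\[
(D^\pm)'\ge(1+2r)D^\pm-\epsilon_1(\xi)\,r ,
\]
for some positive function $\epsilon_1(\xi)\downarrow0$. If $D^\pm\ge\epsilon_1(\xi)$ at some level, then $D^\pm$ grows by a factor at least $1+r$ at that level and at each later regular level. Recall that $c\delta\le r\le C\delta$ and $\sum_i\delta_i=\infty$. So there is a function $\epsilon(\xi)\to0$ with the following property:
\begin{quote}
$(*)$ If $|D|\ge\epsilon(\xi)$ at a regular level, then $D$ keeps its sign at all later regular levels, and only finitely many levels are regular.
\end{quote}
We take $b$ so large that $\epsilon(\xi)<\eta_0/2$ for all $\xi\ge b$.

\emph{Choice of $h_*$.} At each level, $D_k$ is a continuous function of $h$, by dominated convergence. Also $D_0$ is increasing in $h$. By \eqref{eq:init}, there are $h_-<h_+$ in $[-s,s]$ with $D_0(h_\pm)=\pm\frac34\eta_0$.

Let $\mathcal O_\pm$ be the set of $h\in[h_-,h_+]$ such that, for some $k$, we have $\pm D_k>\eta_0/2$ and $|D_i|<\eta_0$ for all $i\le k$. These two sets are relatively open, they contain $h_\pm$ respectively, and they are disjoint by $(*)$. So some $h_*\in[h_-,h_+]$ belongs to neither. Since $|D'-D|<\eta_0/2$ at regular levels, induction shows that $|D_k(h_*)|\le\eta_0/2$ for all $k$. All levels are then regular, and $(*)$ gives \eqref{eq:crit}.

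\emph{Proof of \eqref{eq:S}.} By \eqref{eq:m3} and \eqref{eq:crit},
\[
2\Delta\ell-o(\delta)\le\log(m_3'/m_3)\le2\Delta m_0+o(\delta).
\]
We sum over the levels and use $c\xi^2\le m_3\le C\xi^2$. It only remains to note that $\sum_{i<k}(\Delta(m_0-\ell))_i=o(\log\xi_k)$, by \eqref{eq:strip}.
\end{proof}

\section{Proof of Theorem \ref{th:gen}}\label{sec:proof}

Relations \eqref{eq:crit} and \eqref{eq:init} at level $0$ show that $|h_*+s\log(2\fm)|\le\eta$ for $b$ large. From now on $b$ is fixed, and we absorb $e^{h_*}$ into the weights, so that $h_*=0$. Constants may now depend on $b$, on the law of $w_1$ and on the auxiliary parameters introduced below, but not on $k$ or $\eps$.

Let $V^{(\eps)}$ be the norm of a block computed with the weights $e^{s\eps}w_n$. We first relate the free energy to a single level. The second bound is the rare-stretch strategy of \cite{BG}.

\begin{lem}\label{lem:F}
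There are constants $C,C_1,c_1$ such that, at every level and for all $\eps,v\ge0$:
\begin{enumerate}
\item[(i)] $F(s\eps)\le C\,\E[V^{(\eps)}]/(\rho N)$;
\item[(ii)] if $\pi_v:=\PP(\text{clean},\ X+\eps\sn\ge v)\ge C_1e^{-v}$, then $F(s\eps)\ge c_1e^{-v}/N$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Cut each path into its pieces in blocks, and use \eqref{eq:jump} with $\kappa_d\le C/\rho$. This gives
\[
Z_n(s\eps)\le CN^s\prod_{j\le\lceil n/N\rceil}\big(1+(CV_j^{(\eps)}/\rho)^s\big).
\]
The claim follows from $\log(1+t^s)\le st$ and the law of large numbers.

(ii) Fix $j_0\ge2$ such that $u(n)\ge\frac12n^{-s}$ for $n\ge j_0-1$. Select the blocks whose index is a positive multiple of $j_0$ and in which the event defining $\pi_v$ occurs. By Jensen's inequality, the inner paths of such a block have total perturbed weight at least $\frac12N^sV^se^{s\eps\sn}\ge\frac12N^se^{sv}$.

Keep only the paths that follow an inner path in each selected block and meet no other block. The differences $G$ between successive selected indices are i.i.d., with mean $j_0/\pi_v$. Each corresponding jump has weight at least $\frac12(2GN)^{-s}$. The law of large numbers and $\E\log G\le\log(j_0/\pi_v)$ give
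\[
F(s\eps)\ge\frac{\pi_v}{j_0N}\,\big(sv+s\log\pi_v-C\big).
\]
This proves (ii) if $C_1$ is large.
\end{proof}

The two propositions below measure the response of the critical system to a perturbation. We put $\Xi:=\xi\log^3\xi$.

\begin{prop}\label{prop:Q}
Let $\eta\in(0,\frac12)$. For $k$ large and $0<\eps\le\xi_k^{-2-3\eta}$, we have $\E[V^{(\eps)}]\le C/\xi$ at level $k$.
\end{prop}

\begin{prop}\label{prop:n}
As $k\to\infty$, we have $\E[\sn V;\ \text{clean},\ 0\le X\le\Xi]\ge\xi^{1-o(1)}$.
\end{prop}

We complete the proof of the theorem before proving them. Lemma \ref{lem:F}(i) with $\eps=0$, together with (H), gives $F(0)\le1/N_k$ for large $k$. So $F(h)=0$ for $h\le0$. In the same way, Proposition \ref{prop:Q} gives, for $k$ large,
\begin{equation}\label{eq:Fup}
F\big(s\,\xi_k^{-2-3\eta}\big)\le e^{b-\xi_k}.
\end{equation}

For the lower bound, take $\eps:=\xi^{-2+\eta}$ and suppose that $F(s\eps)<c_1e^{-3\Xi}/N$. By Lemma \ref{lem:F}(ii), we then have $\pi_v\le C_1e^{-v}$ for $0\le v\le3\Xi$. Let $\sn_0:=\eps^{-1}\log^2\xi$. We split the expectation in Proposition \ref{prop:n} into three parts.
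\begin{itemize}
\item The event $\{\sn\le\sn_0\}$ contributes at most $\sn_0m_0$.
\item On $\{\sn>\sn_0,\ X+\eps\sn\le3\Xi\}$ we have $\sn V\le\sn_0e^{-\log^2\xi}e^{X+\eps\sn}$. By the bound on $\pi_v$, this event contributes at most $C\sn_0\,\Xi\,e^{-\log^2\xi}$.
\item On the remaining event we use $\sn\le N\le e^\Xi$ and $V\le e^\Xi$. It contributes at most $e^{2\Xi}\pi_{3\Xi}\le C_1e^{-\Xi}$.
\end{itemize}
The total is $O(\xi^{1-\eta}\log^2\xi)$, which contradicts Proposition \ref{prop:n} for large $k$. Hence, for $k$ large,
\begin{equation}\label{eq:Flow}
F\big(s\,\xi_k^{-2+\eta}\big)\ge c_1\exp\big(-4\xi_k\log^3\xi_k\big).
\end{equation}
Since $F$ is monotone, $\xi_{k+1}/\xi_k\to1$ and $\eta$ is arbitrary, \eqref{eq:Fup} and \eqref{eq:Flow} give $F(\eps)=\exp(-\eps^{-1/2+o(1)})$. This proves Theorem \ref{th:gen}.\qed

\medskip
Both propositions concern the linearization of \eqref{eq:DR}. When $m_1=\frac12$, the test function $x$ is an eigenfunction of the linearized equation, with eigenvalue $2m_0$. To absorb the errors near $x=0$, we replace it by a slightly concave power for the upper bound, and by a slightly convex power for the lower bound. In both cases we use that, for $c_0:=1/(4M)$ and at every level,
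\begin{equation}\label{eq:c0}
\int_{y\ge c_0\xi}y\,g(\dd y)\ge m_1-c_0\xi m_0\ge\tfrac15 .
\end{equation}

\subsection{Proof of Proposition \ref{prop:Q}}

Let $\eps\in(0,1]$ and $\phi(n):=(e^{\eps n}-1)/\eps\ge1$. For a block, define
\[
Q:=\Big(\sum_A\widehat w(A)\,\phi(|A|)^s\Big)^\gamma\ge V,
\qquad q(\varphi):=\E[Q\varphi(\log Q)].
\]
By Minkowski's inequality, $V^{(\eps)}\le V+\eps Q$. Put $\nu:=1-\eta$ and $\bar q:=q(\br x^\nu)$. It suffices to show that
\begin{equation}\label{eq:small}
\eps\,\bar q\le\delta/\xi .
\end{equation}

\emph{One step.} We claim that if \eqref{eq:small} holds at some level, then for admissible $\varphi\le C\br x^\nu$,
\begin{equation}\label{eq:qrec}
q'(\varphi)\le q(\mathcal T\varphi)+o(\delta)\,\bar q,\qquad
\mathcal T\varphi(x):=\varphi(x-\Delta)\ind_{\{x\ge\theta\}}+2\Delta\int\varphi(x+y)\,g(\dd y).
\end{equation}
Indeed $\phi(\sum_{j\in J}n_j)=\sum_{\emptyset\ne H\subset J}\eps^{|H|-1}\prod_{j\in H}\phi(n_j)$. By \eqref{eq:cJ} and Minkowski's inequality, $Q'$ is at most the $\ell^s$ norm, over $J$, of the numbers
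\[
c_J\sum_{\emptyset\ne H\subset J}\eps^{|H|-1}\,V_{J\setminus H}\prod_{j\in H}Q_j .
\]
We now argue as for Proposition \ref{prop:up}. The second inequality in \eqref{eq:sub} separates the terms of the inner sum, at the cost of a factor $2^{|J|/\sqrt\xi}$ when $|J|\ge2$. The four contributions are as follows.
\begin{itemize}
\item As in \eqref{eq:dead}, the central singletons with $\log Q_j<\theta$ give at most $Ce^{-\alpha\gamma\sqrt\Delta}(\bar q^\gamma+\bar q)$. This is $o(\delta)\bar q$, because $\bar q\ge m_0\ge c/\xi$.
\item The other central singletons give at most the first term of $q(\mathcal T\varphi)$.
\item For central pairs, $Q_iV_j$ and $V_iQ_j$ give at most the second term, up to $o(\delta)\bar q$. The products $\eps Q_iQ_j$ give $O(\Delta\eps\bar q^2)=O(\delta^2)\bar q$.
\item Each term of a residual type gives at most $C^{|J|}c_J\,\bar q\,(M/\xi)^{|J|-1}$, by (H) and \eqref{eq:small}. By \eqref{eq:res}, their sum is $O(\delta^2)\bar q$.
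\end{itemize}
This proves \eqref{eq:qrec}.

\emph{The test function.} Fix $z_0\in(0,1)$ with $(z_0/c_0)^{1-\nu}\le\nu/2$, and let $a:=\eta z_0/4$. Set $\varphi_k(x):=(a\xi_k+x^+)^\nu$. At large levels, $\xi^{-\nu}\varphi_{k+1}$ is admissible. We claim that, uniformly in $x$,
\begin{equation}\label{eq:super}
\mathcal T\varphi_{k+1}(x)\le\big(1+2r+(\eta/4+o(1))\delta\big)\,\varphi_k(x).
\end{equation}
For $x<\theta$, the left side is $O(\delta)\xi^\nu$, so the claim holds. For $x\ge\theta$, put $z:=a\xi+x$. By concavity,
\[
\varphi_{k+1}(x-\Delta)\le z^\nu-(\theta-a\Delta)\,\nu z^{\nu-1}.
\]
Also $\varphi_{k+1}(x+y)\le(1+O(\delta))(z+y^+)^\nu$, and $(z+y^+)^\nu-z^\nu\le\nu z^{\nu-1}y^+$. If $z\le z_0\xi$ and $y\ge c_0\xi$, the last bound improves to $(z+y)^\nu-z^\nu\le y^\nu\le\frac12\nu z^{\nu-1}y$. Using \eqref{eq:crit} and \eqref{eq:c0}, we find
\[
\mathcal T\varphi_{k+1}(x)\le(1+2r+o(\delta))\,z^\nu
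+\Delta\,\nu z^{\nu-1}\big(a+o(1)-\tfrac15\ind_{\{z\le z_0\xi\}}\big).
\]
The last term is negative for $z\le z_0\xi$. Otherwise it is at most $(a/z_0+o(1))\delta z^\nu$. This proves \eqref{eq:super}.

\emph{Iteration.} Let $q_k$ be the value of $q(\varphi_k)$ at level $k$, so that $\bar q\le(a\xi)^{-\nu}q_k$. Fix a level $k_0$ beyond which the above estimates hold. Since $Q\le Ne^NV$, the number $q_{k_0}$ is bounded uniformly in $\eps$. As long as \eqref{eq:small} holds at the levels $k_0,\dots,i-1$, relations \eqref{eq:qrec}, \eqref{eq:super} and \eqref{eq:S} give $q_i\le C\xi_i^{2+\eta}$. Hence, at level $i$,
\[
\eps\,\bar q\,\xi_i/\delta_i\le C\eps\,\xi_i^{2+2\eta}\log\xi_i .
\]
If $\eps\le\xi_k^{-2-3\eta}$ and $k$ is large, the right side is at most $1$ for every $i\le k$. By induction, \eqref{eq:small} holds at all levels from $k_0$ to $k$.\qed

\subsection{Proof of Proposition \ref{prop:n}}

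Fix $\nu\in(1,2)$, and set
\[
\varphi_k(x):=((x-\Delta_k)^+)^\nu\,\ind_{\{x\le\Xi_k\}},\qquad
\Phi_k:=\E[\sn V\varphi_k(X);\ \text{clean}]\quad\text{at level }k .
\]
We have $\Phi_k>0$ for large $k$, by \eqref{eq:c0}, (H) and \eqref{eq:clean}. Note also that $\Xi'\ge\Xi+\xi\log\xi$.

We bound $\Phi_{k+1}$ from below by restricting to the disjoint events of Proposition \ref{prop:low}. On $E_j$ we keep only the case $\Delta<X_j\le\Xi$. On $E_{ij}$ we treat the terms $\sn_i$ and $\sn_j$ separately. For $\sn_i$ we keep only the case $\Delta<X_i\le\Xi$ and $X_j\le\xi\log\xi$, and symmetrically for $\sn_j$. In all these cases $X'\le\Xi'$. By independence and \eqref{eq:G},
\[
\Phi_{k+1}\ge\E\big[\sn V\,\Psi(X-\Delta);\ \text{clean},\ \Delta<X\le\Xi\big],
\]
where, for $z>0$,
\[
\Psi(z):=(1-o(\delta))\big((z-\Delta'-1)^+\big)^\nu
+(2-o(1))\Delta\int_{\theta\le y\le\xi\log\xi}\big((z+y-3\Delta)^+\big)^\nu g^c(\dd y).
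\]
By convexity, the first term is at least $z^\nu-(1+o(1))\Delta\nu z^{\nu-1}-o(\delta)z^\nu$. By (H) and \eqref{eq:clean}, the second term is at least
\[
2\Delta\int_{y\ge\theta}(z+y)^\nu g(\dd y)-o(\delta)(z+\xi)^\nu .
\]
We always have $(z+y)^\nu-z^\nu\ge\nu z^{\nu-1}y$. Fix $z_0>0$ with $\nu z_0^{\nu-1}\le\frac12c_0^{\nu-1}$. For $z\le z_0\xi$ and $y\ge c_0\xi$, we have the better bound
\[
(z+y)^\nu-z^\nu\ge y^\nu\ge\nu z^{\nu-1}y+\tfrac12(c_0\xi)^{\nu-1}y .
\]
By \eqref{eq:crit}, $2\int_{y\ge\theta}y\,g(\dd y)=1+o(1)$, so the terms in $\Delta\nu z^{\nu-1}$ cancel to leading order. Using \eqref{eq:c0}, we obtain at large levels
\[
\Psi(z)\ge(1+2\Delta\ell)z^\nu+c\,\delta\,\xi^\nu\ind_{\{z\le z_0\xi\}}-o(\delta)(z+\xi)^\nu
\ge(1+2\Delta\ell-o(\delta))\,z^\nu .
\]
Hence $\Phi_{k+1}\ge(1+2\Delta\ell-o(\delta))\Phi_k$, and \eqref{eq:S} gives $\Phi_k\ge\xi_k^{2-o(1)}$. Since $\varphi_k\le\Xi_k^\nu\ind_{[0,\Xi_k]}$, the expectation in the proposition is at least $\xi^{2-\nu-o(1)}$. Letting $\nu\downarrow1$ completes the proof.\qed

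\end{document}
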